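\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\be}{\bar{e}}

\title{Limits of binary search trees under biased deletions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This article studies a binary search tree of size $n$ after many random deletions and insertions, when each deletion uses the successor with probability $p$ and the predecessor otherwise. The main result is the limit law of the depths for every $p>1/2$, including the classical case $p=1$. The depths fluctuate on the scale $n^{1/4}$ according to a Brownian motion, and the height is asymptotically normal, with a ratio of variance to mean equal to $3-2\sqrt2$ whatever the bias.

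We also let $p$ depend on $n$, and show that the tree degenerates as soon as $p-1/2$ exceeds $1/n$ by a polylogarithmic factor. Like a Mallows tree, it then converges to a segment in the Gromov--Hausdorff--Prokhorov topology, but with a non-uniform measure.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A binary search tree built from a uniform permutation has logarithmic height, and several recent works ask what happens for other inputs~\cite{ABC,Cor,CDF}. For Mallows permutations with a fixed parameter $q\neq1$, Corsini~\cite{Cor} described the tree as a long spine carrying small subtrees, and proved that its scaling limit is a segment. He also asked how such limits change when the bias vanishes as the size grows.

In these models the bias comes from the input. An older and less understood source of bias is the data structure itself. Hibbard~\cite{Hib} introduced the standard deletion algorithm in 1962, and showed that a random deletion leaves the shape of a random tree correctly distributed. Knott~\cite{Kno} discovered that this fails after one more insertion, and the exact analysis of trees with three nodes already involves Bessel functions~\cite{JK}. Eppinger's experiments~\cite{Epp} showed that long sequences of updates damage the tree. Culberson and Munro~\cite{CM89,CM90} conjectured that the average depth becomes of order $\sqrt n$, and proved this in a simplified model where the deleted key is reinserted. Culberson and Evans~\cite{CE} then reported that even very slight asymmetries lead to degeneration. We refer to~\cite{Pan} for the history.

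In this work we consider the family of rules interpolating between Hibbard's algorithm and its mirror image. For every fixed bias, we determine the joint limit law of the depths, the height and the path length (Theorem~\ref{thm:clt}). For a vanishing bias, we locate the onset of degeneration up to logarithmic factors (Theorem~\ref{thm:shape}), and we identify the limit of the tree beyond it (Theorem~\ref{thm:ghp}).

\medskip

The idea that the nodes of the spine move as coalescing particles is due to Culberson and Munro. With fresh keys, these particles move in a random environment which keeps a memory of their passage. The proofs rest on two further ingredients. The first is a description of this memory by a function whose integral is an explicit process. The second is a comparison of generators, which removes the constraint of having exactly $n$ keys with an error smaller than the fluctuations. We combine them with standard corrector and martingale techniques, and with a known formula for four coalescing Brownian motions~\cite{bA,TZ}. The constant $3-2\sqrt2$ appears in the central limit theorem of Glinyanaya and Fomichov~\cite{GF} for coalescing Brownian motions.

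\subsection{Main results}

The \emph{right deletion} of the key held by a node $w$ is defined as follows. If $w$ has no right child, then $w$ is removed. Otherwise, the next larger key is moved into $w$, and the node which held it is removed. In both cases the removed node has at most one child, which takes its place. This is Hibbard's algorithm. The \emph{left deletion} is its mirror image.

Start from any binary search tree on $n$ independent uniform keys in $[0,n]$. An \emph{update} chooses one of the keys uniformly, deletes it by a right deletion with probability $p$ and by a left deletion otherwise, and then inserts a fresh uniform key as a leaf. By symmetry we take $p>1/2$.

The results involve the speed $v=v(p)$ and the diffusivity $\sigma^2=\sigma^2(p)$ of a random walk studied in Section~\ref{sec:one}. We prove there that $\sigma$ is continuous and positive on $[1/2,1]$, that $v>0$ on $(1/2,1]$, and that
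\[
v(1)=1,\qquad \sigma^2(1)=2,\qquad v(p)=(2p-1)^{1+o(1)}\ \text{ as }p\downarrow1/2 .
\]
Let $T_{n,p}$ be the tree after $m$ updates, where $m=m_n$ is any integer with $m\geq\min\{3n^2/v,n^3\}$. Write $d_i$ for the depth of its $i$-th smallest key, $h=\max_i d_i$ for its height, and $\bar d=\frac1n\sum_id_i$ for its average depth. Finally, set
\[
\mu=2\sqrt{\frac{vn}{\pi\sigma^2}}\qquad\text{and}\qquad\kappa=3-2\sqrt2 .
\]

\begin{thm}[Gaussian limit of the depths]\label{thm:clt}
Fix $p\in(1/2,1]$ and let $B$ be a standard Brownian motion. Then, jointly in the sense of finite-dimensional distributions,
\begin{gather*}
\left(\frac{d_{\lceil un\rceil}-\mu(1-\sqrt u)}{\sqrt{\kappa\mu}}\right)_{0<u\leq1}\longrightarrow\big(B(1-\sqrt u)\big)_{0<u\leq 1},\\
\frac{h-\mu}{\sqrt{\kappa\mu}}\longrightarrow B(1),\qquad
\frac{\bar d-\mu/3}{\sqrt{\kappa\mu}}\longrightarrow\int_0^1B(1-\sqrt u)\,du .
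\end{gather*}
The last variable is normal with variance $1/5$.
\end{thm}

For Hibbard's algorithm we have $\mu=\sqrt{2n/\pi}$, in agreement with the prediction of Culberson and Munro, and the limit law of the height reads
\[
\frac{h-\sqrt{2n/\pi}}{(\sqrt2-1)(2n/\pi)^{1/4}}\longrightarrow\textsc{Normal}(0,1).
\]
For a Mallows tree dominated by its spine, the corresponding ratio of variance to mean is $q$~\cite[Theorem~1.3]{ABC}, which tends to $1$ when the spine becomes sparse. The smaller ratio $\kappa$ reflects a repulsion between the keys of the spine.

The next result allows the bias to vanish. By the \emph{spine} we mean the path from the root to the smallest key.

\begin{thm}[Degeneration under a small bias]\label{thm:shape}
Let $p=p_n\in(1/2,1]$ be either identically $1$ or bounded away from $1$. There is a constant $C$ such that, with probability $1-n^{-\omega(1)}$, every node of $T_{n,p}$ is within distance $\log^Cn$ of the spine, and
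\[
\max_{1\leq i\leq n}\Big|d_i-\mu\big(1-\sqrt{i/n}\big)\Big|\leq\big(1+\mu^{2/3}\big)\log^Cn .
\]
\end{thm}

Thus, for $p=1/2+n^{-a}$, the height is $n^{(1-a)/2+o(1)}$ if $0<a<1$, and is at most polylogarithmic if $a\geq1$. Our last result concerns two of the topologies considered in~\cite{Cor}.

\begin{thm}[Strong GHP and subtree size limits]\label{thm:ghp}
In the setting of Theorem~\ref{thm:shape}, assume that $n(2p-1)\geq\log^Kn$ for a large enough constant $K$. Then the following holds almost surely, under any coupling of the trees. The tree $T_{n,p}$, with its graph distance divided by $\mu$ and its uniform measure, converges to $([0,1],|\cdot|,2y\,dy)$ in the Gromov--Hausdorff--Prokhorov (GHP) topology. Moreover, the proportion of nodes below a fixed vertex of the infinite binary tree tends to $1$ if this vertex is on the leftmost path, and to $0$ otherwise.
\end{thm}

Theorems~\ref{thm:clt}, \ref{thm:shape} and~\ref{thm:ghp} are proved in Sections~\ref{sec:clt}, \ref{sec:shape} and~\ref{sec:ghp} respectively. In Section~\ref{sec:knuth} we show that, for $p=1$, they also hold for the variant of Hibbard's algorithm found in most textbooks.

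\section{Notations and background work}

In this section we fix our conventions and introduce the coalescing paths which drive the tree.

\subsection{Conventions}

Let $\ell=\lceil\log^2n\rceil$ and $L=\ell^3$. A quantity is \emph{negligible} if it is $O(n^{-A})$ for all $A$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. We write $\tO(a)$ for a quantity bounded in absolute value by $a\ell^C$. The constants $c,C>0$ may change from line to line.

All bounds are uniform in the remaining parameters, so we may intersect polynomially many events which hold w.o.p. The moments of our random variables are at most polynomial in $n$. Events of negligible probability thus contribute negligibly to expectations, and we often omit such terms. The parameter $p$ is as in Theorem~\ref{thm:shape}, and we also allow $p=1/2$ in Section~\ref{sec:poisson}.

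We use Freedman's inequality~\cite{Fre} in continuous time~\cite[Lemma~2.1]{vdG}. If $M$ is a martingale with $M_0=0$, jumps bounded by $b$ and predictable bracket $\langle M\rangle$, then
\[
\prob\big(\exists s:|M_s|\geq a,\ \langle M\rangle_s\leq w\big)\leq2e^{-a^2/(2w+2ab)} .
\]
A union bound over dyadic $w$ shows that w.o.p., as long as $\langle M\rangle_s\leq n^C$,
\begin{equation}\label{eq:freedman}
M_s=\tO\big(1+b+\langle M\rangle_s^{1/2}\big).
\end{equation}

\subsection{Keys and paths}

It is convenient to place keys on the whole line. Every key dies at rate $1$, and carries an independent mark which is \emph{right} with probability $p$ and \emph{left} otherwise. We use two rules for births.
\begin{itemize}
\item In the \emph{Poisson dynamics}, keys are born at rate $dx\,dt$. A Poisson process of intensity $1$ is stationary.
\item In the \emph{fixed-size dynamics}, the keys outside $[0,n]$ follow the Poisson dynamics. There are $n$ keys in $[0,n]$, and each death among them is immediately followed by a uniform birth in $[0,n]$. In the stationary version these $n$ keys are independent and uniform.
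\end{itemize}
We write $\eta_t$ for the set of keys at time $t$, and $x^-,x^+$ for the nearest keys on either side of $x$. A \emph{path} stays on a key $x$ until it dies, and then jumps to $x^+$ or $x^-$ according to the mark of $x$, before any simultaneous birth. Paths preserve their weak order, and stay together once they meet.

To keep configurations finite, we discard the keys outside $[-n^4,n^4]$ and put immortal keys at both ends. Our paths start at distance $O(n^2)$ from the origin and run for a time $O(n^2)$. By the next lemma the truncation has a negligible effect on them, and we use translation invariance up to negligible errors.

A configuration is \emph{regular} if every subinterval of length $\ell$ contains between $c\ell$ and $\ell/c$ keys. All statements hold for any fixed small $c>0$, and we allow $c$ to decrease a bounded number of times.

\begin{lemma}\label{lem:local}
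\emph{(a)} W.o.p., both stationary dynamics, as well as the Poisson dynamics started from a regular configuration, remain regular during a time $O(n^2)$, and no path moves by more than $2\ell r$ in a time $r\geq\ell$.

\emph{(b)} Couple two Poisson dynamics started from regular configurations, by using the same new keys and the same lifetimes and marks for common keys. W.o.p.\ they agree from time $\ell$ onwards, and any path started farther than $\ell^3$ from all initial discrepancies is the same in both.
\end{lemma}

\begin{proof}
Consider an interval of length $\ell$ and a unit period of time. The number of keys alive throughout the period, and the number alive at some moment of it, have means of order $\ell$ and satisfy Chernoff bounds. This gives regularity. A path then jumps at rate $1$, each time by at most $\ell$, which proves~(a). For~(b), all initial keys are dead at time $\ell$ w.o.p., and until then a path only inspects keys within $3\ell^2$ of its starting point.
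\end{proof}

A \emph{state} is a configuration together with the positions of finitely many paths. We write $\cL$ and $\cL_n$ for the generators of the Poisson and fixed-size dynamics on states.

\section{The Poisson dynamics}\label{sec:poisson}

This section estimates the probability that given paths meet. Unless stated otherwise, the Poisson dynamics starts from a deterministic regular configuration.

\subsection{A single path}\label{sec:one}

Let $f:\mathbb R\to[0,1]$ be integrable, with integral $\|f\|$. Start a path $X$ on a key at the origin, the other keys forming a Poisson process of intensity $1-f$. Apart from the key on which it lands, a jump only reveals that the interval it crosses is empty. Hence, given the trajectory up to time $t$, the other keys form a Poisson process of intensity $1-f_t$. Here $\partial_tf_t=-f_t$ between jumps, and $f_t$ is reset to $1$ on each crossed interval.

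At a jump, the integral of $1-f_{t-}$ over the crossed interval is a standard exponential variable. Thus $\|f_t\|$ decays at rate $1$, and increases at rate $1$ by independent standard exponentials. The length of a jump is at most the new value of $\|f_t\|$.

If we start instead from a regular configuration, this description holds from time $\ell$ onwards, up to a negligible error, with $\|f_t\|=\tO(1)$ w.o.p. To see this, condition also on the lifetimes and marks of the initial keys, and apply the same argument to the new keys. The initial keys are dead at time $\ell$ w.o.p., and $f_\ell=e^{-\ell}$ outside the range of the trajectory.

\begin{lemma}\label{lem:mix}
There are continuous functions $v$ and $\sigma^2$ of $p\in[1/2,1]$ with the following property. If $Z_r=X_r-X_0-vr$, then for all integers $L\leq r\leq n$, both $\E[Z_{r+1}-Z_r]$ and $\E[Z_{r+1}^2-Z_r^2]-\sigma^2$ are negligible.
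\end{lemma}

\begin{proof}
Consider two copies of the process above with $\|f_0\|,\|f_0'\|\leq n$, each function being seen from its own path. Use the same jump times and directions, and couple the lengths of the jumps maximally. Two jumps differ with probability at most $\int|f_t-f_t'|$, which decreases at least at exponential rate $1$ while the jumps agree. Let $R_t=\|f_t\|+\|f_t'\|$. From a stopping time with $R_t\leq1/2$, the probability that a next disagreement occurs, and does so after a delay at least $r\geq0$, is therefore at most $e^{-r}/2$.

The conditional mean of $R_{t+1}$ is at most $R_t/e+2$. Moreover, from $R_t\leq10$, three units of time without jumps bring $R$ below $1/2$. By the usual drift criterion, the time needed to go from $R_t\leq3n$ to $[0,1/2]$ exceeds $\ell$ with probability at most $Cne^{-c\ell}$. We now make up to $\ell$ attempts, each consisting of waiting for $R\leq1/2$ and then for a disagreement. Except with probability $e^{-c\ell}$, all jumps after time $2\ell^2$ agree.

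On the untruncated line, the process with $f_0=0$ does not depend on $n$. Compare it with its own time shifts. It follows that its increments after time $r$ converge in total variation, at rate $Ce^{-c\sqrt r}$, to those of a process with stationary increments. The unit increments $(\zeta_k)$ of the limit have all moments, and their covariances decay at a rate of the same form. Define
\[
v=\E\zeta_0,\qquad\sigma^2=\operatorname{Var}\zeta_0+2\sum_{k\geq1}\operatorname{Cov}(\zeta_0,\zeta_k).
\]
The coupling gives the first claim. For the second, let $\Delta=Z_{r+1}-Z_r$ and $r'=r-\lfloor L/2\rfloor$, and write
\[
Z_{r+1}^2-Z_r^2=\Delta^2+2\Delta(Z_r-Z_{r'})+2\Delta Z_{r'} .
\]
Conditioning at time $r'$ shows that the last term has negligible mean. The other two can be evaluated in the stationary process, where their total mean is $\sigma^2$ up to a negligible error. Finally, all estimates are uniform in $p$, so $v$ and $\sigma^2$ are uniform limits of finite-time expectations, which are continuous in $p$.
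\end{proof}

For a key $x\in\eta$, define the corrected position
\[
H(\eta,x)=\int_L^{L+1}\big(\E_{\eta,x}[X_r]-vr\big)\,dr .
\]
It is non-decreasing in $x$. On regular states, Lemmas~\ref{lem:local} and~\ref{lem:mix} give
\begin{equation}\label{eq:H}
H=x+\tO(1),\qquad\cL H=\E_{\eta,x}[X_{L+1}-X_L]=v+\text{negligible},
\end{equation}
and a key farther than $\ell^3$ from $x$ has a negligible effect on $H$. When $x$ dies, $H$ jumps by
\[
J_\pm=H(\eta\setminus\{x\},x^\pm)-H(\eta,x).
\]
Set $\nabla H=J_+-J_-\geq0$. Let $\gamma=p(1-p)(\nabla H)^2$ if $p<1$, and $\gamma=J_+^2$ if $p=1$.

\begin{lemma}\label{lem:noise}
For $2\ell\leq r\leq n$, both $\nabla H(\eta_r,X_r)$ and $\gamma(\eta_r,X_r)$ have mean at least $\ell^{-C}$. The first bound also holds when $H$ and $X$ are defined with different values of $p$.
\end{lemma}

\begin{proof}
Suppose first that the path is at the origin and the other keys form a Poisson process $P$ of intensity $1$. Then $\nabla H$ is the increment of $H(P,\cdot)$ over the gap of $P$ containing the origin, whose length $G$ has density $ye^{-y}$. If we average the position of the origin over $[0,n]$, these increments telescope, so that $\E[\nabla H/G]=1+\tO(1/n)$. Gaps shorter than $\delta$ contribute $\tO(\delta)$. Taking for $\delta$ a large negative power of $\ell$ gives $\E\nabla H\geq\delta/2$, and hence the bound on $\gamma$ for $p<1$. If $p=1$, the keys to the right of the path form a Poisson process both before and after its jump, so $\E J_+=1$ and $\E\gamma\geq1$.

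In general, $\|f_{r-K\log\ell}\|=\tO(1)$ w.o.p., with an exponent independent of the constant $K$. With conditional probability $\ell^{-K}$, the path does not jump between this time and $r$. The other keys are then within total variation distance $\|f_r\|\leq\ell^{C-K}$ of $P$. Since $\nabla H$ and $\gamma$ are non-negative and $\tO(1)$, it suffices to take $K$ large.
\end{proof}

\begin{prop}\label{prop:const}
We have $v(1)=1$, $\sigma^2(1)=2$, $\sigma>0$ on $[1/2,1]$, and $v>0$ on $(1/2,1]$. As $p\downarrow1/2$, the ratio $v/(2p-1)$ lies between $|\log(2p-1)|^{-C}$ and $|\log(2p-1)|^{C}$.
\end{prop}

\begin{proof}
For $p=1$ and $f_0=0$, the path is a compound Poisson process with standard exponential jumps, which gives the two values.

For fixed $p$, the process $H(\eta_s,X_s)-vs$ has negligible drift, and its bracket grows at rate at least $\gamma$. Comparing second moments at time $n$ gives $n\ell^{-C}\leq2\sigma^2n+\tO(1)$. Hence $\sigma>0$.

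Now define $H$ with parameter $1/2$, for which the speed is $0$ by symmetry, and run $X$ with parameter $p$. This adds $(p-1/2)\nabla H$ to $\cL H$, so
\[
vn+\tO(1)=(p-1/2)\int_0^n\E\big[\nabla H(\eta_s,X_s)\big]\,ds .
\]
The integral lies between $n\ell^{-C}$ and $n\ell^C$. Letting $n\to\infty$ shows that $v>0$, and choosing $n=\lceil(2p-1)^{-2}\rceil$ gives the last claim.
\end{proof}

\subsection{Two and four paths}

Consider two paths $X\leq Y$. Let $D_t=Y_t-X_t$ and $\alpha(t)=\prob(D_t>0)$. We start with a rough bound.

\begin{lemma}\label{lem:meet}
For $1\leq t\leq n^2$, we have $\alpha(t)=\tO\big((1+D_0)/\sqrt t\big)$.
\end{lemma}

\begin{proof}
We may assume that $t$ exceeds a large power of $\ell$. The process $M_s=H(\eta_s,Y_s)-H(\eta_s,X_s)$ is non-negative and has negligible drift. Its jumps are $\tO(1)$, and $M_0=D_0+\tO(1)$.

When $D_s>0$, the death of the key $X_s$ changes $M$ by $J'-J_\pm$, where the change $J'$ of $H(\eta_s,Y_s)$ does not depend on the mark. If $p=1$ then $J'=0$, as a path ignores the keys on its left. In either case the mean square of this jump is at least $\gamma_s=\gamma(\eta_s,X_s)$. By concavity, the drift of $1-\exp(-M_s/\sqrt t)$ is thus at most $-ct^{-1}\gamma_s\one\{D_s>0,M_s\leq\sqrt t\}$. Since also $\prob(M_s>\sqrt t)\leq M_0/\sqrt t$, we obtain
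\[
\int_0^t\E\big[\gamma_s\one\{D_s>0\}\big]\,ds=\tO\big((1+D_0)\sqrt t\big).
\]
On the other hand, Lemma~\ref{lem:noise} applied from time $s-2\ell$ gives, for $2\ell\leq s\leq t$,
\[
\E\big[\gamma_s\one\{D_s>0\}\big]\geq\ell^{-C}\alpha(t)-\ell^C\big(\alpha(s-2\ell)-\alpha(s)\big).
\]
The last term integrates to $\tO(1)$, and the lemma follows.
\end{proof}

Call two paths \emph{close} if they are distinct and at distance at most $\ell^5$. By Lemma~\ref{lem:meet}, close paths meet within time $\tO(1)$ with probability at least $1/2$. So the expected number of integer times at which two given paths are close is $\tO(1)$. The next lemma replaces It\^o's formula.

\begin{lemma}\label{lem:ito}
Consider at most four paths, and let $Z^i_s=X^i_s-vs$. Let $r\geq1$, and let $F(s,z)$ be smooth, with $|\partial_s^a\partial_z^bF|\leq C(t+r-s)^{-a-|b|/2}$ for $s\leq t$ and $a+|b|\leq3$. For $L\leq s\leq t-1$, given a regular state at time $s-L$, the conditional mean of $F(s+1,Z_{s+1})-F(s,Z_s)$ is
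\[
\partial_sF+\frac{\sigma^2}2\sum_{i,j:\,X^i=X^j}\partial_{ij}F+\tO\Big((t+r-s)^{-3/2}+\sum_{i,j\text{ close}}|\partial_{ij}F|\Big),
\]
where the derivatives are taken at $(s,Z_{s-L})$ and the sums refer to time $s-L$.
\end{lemma}

\begin{proof}
Both $\delta=Z_s-Z_{s-L}$ and $\delta'=Z_{s+1}-Z_{s-L}$ are $\tO(1)$ w.o.p. By Taylor's formula, the increment is
\[
\partial_sF+\sum_i(\delta_i'-\delta_i)\partial_iF+\frac12\sum_{i,j}(\delta_i'\delta_j'-\delta_i\delta_j)\partial_{ij}F+\tO\big((t+r-s)^{-3/2}\big).
\]
By Lemma~\ref{lem:mix}, $\delta_i'-\delta_i$ has negligible mean, and $\delta_i'\delta_j'-\delta_i\delta_j$ has mean $\sigma^2$ if the two paths coincide. If they are more than $\ell^5$ apart, they w.o.p.\ only inspect two disjoint deterministic intervals during this period. They are then independent up to a negligible error, and this mean is negligible.
\end{proof}

Define
\[
e_t(y)=\operatorname{erf}\Big(\frac{y}{2\sigma\sqrt t}\Big),\qquad\be_t=1-e_t,\qquad\rho(t)=e_t'(0)=\frac1{\sqrt{\pi\sigma^2t}},
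\]
so that $\partial_te_t=\sigma^2e_t''$. Writing $\be_{ij}=\be_t(z_j-z_i)$, let also
\[
\Psi_t(z)=\be_{12}\be_{34}-\be_{13}\be_{24}+\be_{14}\be_{23}.
\]
This is the formula of~\cite{bA,TZ}. The properties we need are checked below.

\begin{prop}\label{prop:meet}
Let $1\leq t\leq n^2/2$ be an integer and $\beta=\min\{1,(1+D_0)/\sqrt t\}$. Then
\begin{equation}\label{eq:two}
\alpha(t)=\E\big[e_t(D_L)\big]+\tO\big(\beta t^{-1/3}\big).
\end{equation}
For four paths started from keys $z_1\leq z_2\leq z_3\leq z_4$, we have
\begin{equation}\label{eq:four}
\prob\big(X^1_t=X^2_t,\ X^3_t=X^4_t\big)=\Psi_t(z)+\tO\big(t^{-1/3}\big).
\end{equation}
\end{prop}

\begin{proof}
Again we may assume that $t$ exceeds a large power of $\ell$. Let $r=t^{2/3}$ and $r'=\lceil\ell^Kr\rceil$, with $K$ a large constant.

For an integer $t'\in[t/2,t]$, apply Lemma~\ref{lem:ito} to $e_{t'+r-s}(z_2-z_1)$. If $D_{s-L}=0$, the increment is zero. Otherwise the main term vanishes, and the error is $\tO((t'+r-s)^{-3/2})$ because $|e_u''(y)|\leq Cyu^{-3/2}$. Summing with the help of Lemma~\ref{lem:meet} gives
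\[
\E[e_r(D_{t'})]=\E[e_{t'+r-L}(D_L)]+\tO(\beta r^{-1/2}).
\]
By Lemma~\ref{lem:meet}, two paths at distance $y>0$ remain distinct for a time $r'$ with probability at most $\min\{1,\ell^C(1+y)/\sqrt{r'}\}$. For $K$ large this is at most $e_r(y)+r^{-1/2}$. Indeed, $\be_r(y)$ is negligible for $y\geq\ell\sqrt r$, while $e_r(y)\geq y/(2\ell\sqrt r)$ for smaller $y$ by concavity. Therefore
\[
\E[e_r(D_t)]\leq\alpha(t)\leq\E[e_r(D_{t-r'})]+\tO(\beta r^{-1/2}).
\]
Changing the index of $e_t(D_L)$ by $O(r')$ changes its mean by $\tO(\beta r/t)$. This proves~\eqref{eq:two}. For $K$ large, Lemma~\ref{lem:meet} and~\eqref{eq:two} also give
\begin{equation}\label{eq:small}
\prob\big(0<D_t\leq\ell\sqrt r\big)\leq2\big(\alpha(t)-\alpha(t+r')\big)=\tO(t^{-1/3}).
\end{equation}

Now apply Lemma~\ref{lem:ito} to $\Psi_{t+r-s}$. Each product in $\Psi$ involves disjoint pairs of variables, so it solves the heat equation. On $\{z_1=z_2\}$, $\{z_2=z_3\}$ and $\{z_3=z_4\}$, the function $\Psi$ reduces to $\be_{34}$, $\be_{14}$ and $\be_{12}$ respectively. Hence the main term vanishes for every pattern of coincidences. The errors add up to $\tO(r^{-1/2})$, since paths are close at $\tO(1)$ times on average. So $\E\Psi_r(Z_t)=\Psi_t(z)+\tO(t^{-1/3})$.

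The same reductions show that $\Psi_r(Z_t)$ differs negligibly from the indicator of the event in~\eqref{eq:four}, unless two of the paths are at a distance in $(0,\ell\sqrt r]$. We conclude with~\eqref{eq:small}.
\end{proof}

For an interval $I$, let $N_I(t)$ be the number of initial keys $x\in I$ such that the paths from $x$ and $x^+$ are distinct after a time $t$. For such a pair, $e_t(D_L)=\rho(t)D_L+\tO(t^{-3/2})$ w.o.p. The sum of $D_L$ over all pairs telescopes to $|I|+\tO(1)$. Thus~\eqref{eq:two} yields
\begin{equation}\label{eq:mean}
\E N_I(t)=\rho(t)|I|+\tO\big(t^{-1/2}+|I|t^{-5/6}\big).
\end{equation}

\section{Counting paths}

We now study the number of distinct paths, and transfer the results to the fixed-size dynamics.

\subsection{Comparison of the two dynamics}

Let $\iota_z$ add a key at $z$. Let $\delta_y$ remove the key $y$ and move the paths it carries, an average over its mark being understood. For a state $\xi$ with exactly $n$ keys in $[0,n]$, we have
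\begin{equation}\label{eq:gen}
(\cL_n-\cL)F(\xi)=\frac1n\sum_{y\in\eta\cap[0,n]}\int_0^n\big[F(\iota_z\delta_y\xi)-F(\delta_y\xi)-F(\iota_z\xi)+F(\xi)\big]\,dz .
\end{equation}
Say that $F$ has \emph{sensitivity} $a$ if, on regular states, one birth or death changes $F$ by at most $a$, and changes it negligibly when it occurs farther than $\ell^3$ from the paths. The operations $\delta_y$ and $\iota_z$ commute when $y$ carries no path. So the integrand in~\eqref{eq:gen} is then negligible unless both $y$ and $z$ are within $2\ell^3$ of a path.

For a function of one or two paths with sensitivity $a$, it follows that $(\cL_n-\cL)F=\tO(a/n)$. Moreover, under either dynamics, its non-negligible jumps are $O(a)$ and occur at rate $\tO(1)$. Sensitivities are bounded using Lemma~\ref{lem:local}(b) and the following fact.

\begin{lemma}\label{lem:infl}
In the coupling of Lemma~\ref{lem:local}(b), suppose that the initial configurations differ only at $z$. Except with probability $\tO((1+t)^{-1/2})$, all paths started within $\ell^3$ of $z$ before time $\ell$, in either system, are on the same key at time $t\leq n^2$.
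\end{lemma}

\begin{proof}
At time $\ell$, they w.o.p.\ lie within $2\ell^3$ of $z$ in a common regular configuration. Apply Lemma~\ref{lem:meet} to the extreme keys of this interval.
\end{proof}

\begin{prop}\label{prop:conc}
There are $t_*=n^2\ell^{-C_0}$ and $\Lambda=\ell^{C_1}\geq\ell$ such that the following holds w.o.p.\ under either stationary dynamics.

\emph{(a)} During a given period of length $t_*$, all paths satisfy
\[
|X_{s'}-X_s-v(s'-s)|\leq\Lambda\sqrt{\max\{1,s'-s\}}\qquad\text{for all }s<s' .
\]

\emph{(b)} For a given interval $I$ and integer $1\leq t\leq t_*$, and with $b=|I|/\sqrt t$,
\begin{equation}\label{eq:conc}
N_I(t)=\rho(t)|I|+\tO\big(1+\sqrt b+bt^{-1/3}+b\sqrt t/n\big).
\end{equation}
In particular $N_I(t)=\tO(1+b)$.
\end{prop}

\begin{proof}
We stop all processes if the configuration ceases to be regular. The function $H$ has sensitivity $\tO(1)$. By~\eqref{eq:H}, the process $H(\eta_s,X_s)-vs$ thus has drift $\tO(1/n)$, jumps $\tO(1)$, and a bracket growing at rate $\tO(1)$. Apply~\eqref{eq:freedman} from each key and each of the polynomially many times at which the configuration changes. As $(s'-s)/n\leq\sqrt{s'-s}$, this proves~(a).

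For~(b), consider the pairs of paths in the definition of $N_I$. For each pair, take the probability under the Poisson dynamics, given the state at time $s$, that it is distinct at time $t$. Let $G_s$ be the sum of these probabilities. Then $G_t=N_I(t)$, and $G_0$ is given by~\eqref{eq:mean}.

Each term is annihilated by $\partial_s+\cL$, and has sensitivity $\tO((1+t-s)^{-1/2})$ by Lemma~\ref{lem:infl}. It vanishes from the moment its pair has met. A key belongs to at most two pairs which have not met, so a birth or death affects $\tO(1)$ terms non-negligibly. Hence $G$ has jumps $\tO(1)$, and its total bracket and total drift are respectively
\[
\tO\Big(\int_0^t\frac{N_I(s)}{1+t-s}\,ds\Big)\qquad\text{and}\qquad\tO\Big(\frac1n\int_0^t\frac{N_I(s)}{\sqrt{1+t-s}}\,ds\Big).
\]
Let $Q$ be the maximum of $N_I(s)/(1+|I|/\sqrt{1+s})$ over integers $0\leq s\leq t_*$. As $N_I$ is non-increasing, \eqref{eq:freedman} shows that w.o.p., for all integers $1\leq t\leq t_*$,
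\[
|N_I(t)-G_0|\leq\ell^C\Big(1+\sqrt{Q(1+b)}+Q(1+b)\sqrt t/n\Big),
\]
where $C$ does not depend on $C_0$. Choose $C_0$ so that $\ell^C\sqrt{t_*}/n\to0$. Since $G_0=\tO(1+b)$, we get $Q\leq\tO(1+\sqrt Q)+Q/2$. Therefore $Q=\tO(1)$, and~\eqref{eq:conc} follows.
\end{proof}

From now on the stationary dynamics run during negative times. Let $A_s$ be the set of positions at time $0$ of the paths started at time $-s$. Define $N$ from time $-s$. Then w.o.p., for an interval $J$ and $1\leq s\leq t_*$,
\begin{equation}\label{eq:end}
|A_s\cap J|=N_{J-vs}(s)+\tO(1),\qquad\text{and so}\qquad|A_s\cap J|=\tO\big(1+|J|/\sqrt s\big).
\end{equation}
Indeed, by~(a), the two counts differ only through paths started within $2\Lambda\sqrt s$ of an endpoint of $J-vs$. By~(b), these paths have $\tO(1)$ final positions.

\subsection{Gaussian fluctuations}

In this subsection $p>1/2$ is fixed and $\varepsilon=1/100$.

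\begin{lemma}\label{lem:var}
Let $\sqrt n\leq t\leq Cn$ and $t^{1/2+\varepsilon/3}\leq|J|\leq t^{1/2+2\varepsilon}$. Under the stationary Poisson dynamics,
\[
\E|A_t\cap J|=\rho(t)|J|\big(1+\tO(t^{-1/3})\big),\qquad\operatorname{Var}|A_t\cap J|=(\kappa+o(1))\rho(t)|J| .
\]
\end{lemma}

\begin{proof}
By translation invariance the mean is proportional to $|J|$. It can thus be computed with an interval of length $n^2$, for which~\eqref{eq:mean} and~\eqref{eq:end} give the claim.

For the variance, \eqref{eq:end} allows us to consider $N_I(t)$ with $|I|=|J|$. Divide $I$ into $k=O(t^{5\varepsilon})$ cells of equal length $a\sim t^{1/2-3\varepsilon}$. Start a path from the first key after each endpoint of a cell, and let $\chi_i$ indicate that the two paths of the $i$-th cell are distinct at time $t$. By~\eqref{eq:two}, $\E\chi_i=e_t(a)+\tO(t^{-1/3})$.

The variable $N_I(t)-\sum_i\chi_i$ is non-negative and is $\tO(t^{2\varepsilon})$ w.o.p. Its mean is $\tO(t^{-4\varepsilon})$, by~\eqref{eq:mean} and the expansion $e_t(a)=\rho(t)a(1+O(t^{-6\varepsilon}))$. It therefore tends to $0$ in $L^2$, and we may study $\sum_i\chi_i$ instead. For $j\geq1$, Proposition~\ref{prop:meet} gives
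\[
\operatorname{Cov}(\chi_i,\chi_{i+j})=\be_t((j+1)a)\,\be_t((j-1)a)-\be_t(ja)^2+\tO(t^{-1/3}).
\]
The errors sum to $\tO(k^2t^{-1/3})=o(1)$. Since $a\ll\sqrt t\ll|I|$, Taylor's formula and a Riemann sum yield
\[
\operatorname{Var}\sum_i\chi_i=|I|\Big(\rho(t)+2\int_0^\infty\big(\be_t\be_t''-(\be_t')^2\big)+o(\rho(t))\Big).
\]
Integrating by parts, the integral equals $\rho(t)-2\int_0^\infty(\be_t')^2=(1-\sqrt2)\rho(t)$. The result follows, since $1+2(1-\sqrt2)=\kappa$.
\end{proof}

We now cut the keys into blocks which are alternately long and short. Let $x_0=n^{7/10}$. Let $x_{j+1}-x_j$ equal $x_j^{1/2+\varepsilon}$ for even $j$, and $x_j^{1/2+\varepsilon/2}$ for odd $j$. We keep the blocks $J_j=[x_j,x_{j+1})$ with $x_{j+1}\leq n-n^{1/2+\varepsilon}$. There are at most $\sqrt n$ of them. Let $\nu(du)=du/(2\sqrt u)$ on $[0,1]$.

\begin{prop}\label{prop:blocks}
Let $s_j=x_j/v+O(x_j^{1/2+\varepsilon})$ be integers, let $U_j=|A_{s_j}\cap J_j|$, and let $g:[0,1]\to\mathbb R$ be piecewise Lipschitz. Under the stationary fixed-size dynamics,
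\[
\frac1{\sqrt{\kappa\mu}}\Big(\sum_jg(x_j/n)U_j-\mu\int_{x_0/n}^1g\,d\nu\Big)\longrightarrow\textsc{Normal}\Big(0,\int_0^1g^2\,d\nu\Big).
\]
\end{prop}

\begin{proof}
By~\eqref{eq:end}, we may truncate each $U_j$ at $n^{2\varepsilon}$. Fix $\theta\in\mathbb R$, and set $W_j=\exp(i\theta n^{-1/4}g(x_j/n)U_j)$. We claim that, if $j$ ranges over indices of a given parity, then
\begin{equation}\label{eq:factor}
\E^{\mathrm{fixed}}\prod_jW_j=\prod_j\E^{\mathrm{Poisson}}W_j+o(1).
\end{equation}

By Proposition~\ref{prop:conc}(a), we may compute $U_j$ using only the paths launched at time $-s_j$ from the window of points within $\Lambda\sqrt{s_j}$ of $J_j-vs_j$. Include these paths in the state from time $-s_j$ onwards. For $u\leq0$, let $F_j(u,\xi)$ be the mean of $W_j$ under the Poisson dynamics started from $\xi$ at time $u$, and let $\Phi=\prod_jF_j$. At time $0$ we have $\Phi=\prod_jW_j$. At time $-\max_js_j-\ell$, Lemma~\ref{lem:local}(b) shows that $\Phi$ equals the product on the right of~\eqref{eq:factor}, up to a negligible error. It remains to bound the drift of $\Phi$.

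Define the \emph{zone} of $j$ at time $u$ as follows. For $u\geq-s_j$, it is the $2\ell^3$-neighbourhood of the paths of $j$. For $-s_j-\ell\leq u<-s_j$, it is the $2\ell^3$-neighbourhood of the launch window. At earlier times it is empty. By Proposition~\ref{prop:conc}(b), w.o.p.\ its length and its number of keys are $\tO(k_j)$, where
\[
k_j=n^\varepsilon\sqrt{\frac{s_j}{1+(u+s_j)_+}}\;\one\{u\geq-s_j-\ell\}.
\]
By Proposition~\ref{prop:conc}(a), it stays within $\tO(\sqrt{x_j})$ of $J_j+vu$. So the zones of a given parity are disjoint.

A birth or death outside the zone of $j$ changes $F_j$ negligibly. Inside the zone, Lemma~\ref{lem:infl} shows that it changes the set of final positions with probability $\tO((1+|u|)^{-1/2})$. This includes the case where it adds or removes a launched path, since another path is then launched within distance $\ell$. Hence it changes $F_j$ by $\tO(a)$, where $a=n^{2\varepsilon-1/4}(1+|u|)^{-1/2}$.

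Each $F_j$ is annihilated by $\partial_u+\cL$, and no birth or death affects two factors. So $(\partial_u+\cL)\Phi$ is negligible. The integrand of~\eqref{eq:gen} for $\Phi$ is $\tO(a)$ if $y$ and $z$ lie in the same zone, is $\tO(a^2)$ if they lie in different zones, and is negligible otherwise. By the Cauchy--Schwarz inequality,
\[
(\partial_u+\cL_n)\Phi=\tO\Big(\frac1n\sum_jk_j^2a+\frac1{\sqrt n}\sum_jk_j^2a^2\Big).
\]
We have $\int k_j^2a\,du=\tO(n^{4\varepsilon+1/4})$ and $\int k_j^2a^2\,du=\tO(n^{6\varepsilon-1/2})$. Summing over the blocks, the total drift is $\tO(n^{4\varepsilon-1/4})$. This proves~\eqref{eq:factor}.

The sum over each parity therefore has the same limit in law as a sum of independent variables, which are $O(n^{2\varepsilon})$ and whose moments are given by Lemma~\ref{lem:var}. Observe that
\begin{equation}\label{eq:int}
\int_0^x\rho(y/v)\,dy=\mu\sqrt{x/n}=\mu\,\nu\big([0,x/n]\big).
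\end{equation}
The total mean of both sums is thus $\mu\int_{x_0/n}^1g\,d\nu+\tO(n^{1/6})$. The odd blocks have total variance $o(\mu)$, and the even ones have total variance $\kappa\mu\int g^2d\nu+o(\mu)$. Lindeberg's theorem concludes the proof.
\end{proof}

\section{The limits of the trees}

We return to the tree. Realize its $m$ updates as the last $m$ updates in $[0,n]$ before time $0$ of the stationary fixed-size dynamics. This is possible because the update times form a Poisson process of rate $n$, independent of the sequence of operations. Let
\[
\tau=\big\lfloor\min\{2n/v,t_*\}\big\rfloor .
\]
By our assumption on $m$, the tree is w.o.p.\ defined throughout $[-\tau,0]$. The \emph{age} of a node of $T_{n,p}$ is the time since its creation, capped at $\tau$. Note that the key held by a node may change during its life. We write $S$ for the set of keys on the spine at time $0$.

\subsection{The spine}

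The following facts are deterministic.
\begin{itemize}
\item[(T1)] A deletion removes one node with at most one child. It does not change the ancestor relations between the other nodes, and a node of the spine stays on the spine as long as it exists. As new nodes are leaves, every node is at least as old as its descendants.
\item[(T2)] As long as a node exists, its key follows a path. Hence a node of age at least $s$ has its key in $A_s$.
\item[(T3)] As long as a path stays in $[0,n]$, the node holding it can only be replaced by one of its ancestors.
\end{itemize}
To check~(T3), consider the right deletion of the key $x$ held by $w$. If $w$ has a right child, then the paths on $x$ and $x^+$ are both held by $w$ afterwards, and $x^+$ was held by a descendant of $w$. Otherwise, the path on $x$ moves to $x^+$, which is held by an ancestor of $w$ or lies outside $[0,n]$. Left deletions are symmetric.

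\begin{lemma}\label{lem:spine}
W.o.p., the following holds for all integers $1\leq s\leq\tau$.
\begin{itemize}
\item[(i)] Every interval of length $6\Lambda\sqrt s$ in $[vs,n]$ contains the key of a node of age at least $s$.
\item[(ii)] Every key of $S$ above $vs+6\Lambda\sqrt s$ is held by a node of age at least $s$.
\item[(iii)] Every key of $A_s$ in $[0,\min\{vs,n\}-\Lambda\sqrt s)$ belongs to $S$.
\end{itemize}
\end{lemma}

\begin{proof}
We use Proposition~\ref{prop:conc}(a). For~(i), let $y$ be the midpoint of the interval, and start a path at time $-s$ within $\ell$ of $y-vs$. It stays in $[0,n]$ and ends in the interval, so~(T3) applies. Claim~(ii) follows from~(i) and~(T1), because a node of the spine is an ancestor of all nodes with smaller keys.

For~(iii), a path from time $-s$ which ends at such a key started below $0$ and never exceeded $n$. When it last entered $[0,n]$, it landed on the smallest key of the tree, which is on the spine. It remained on the spine by~(T1) and~(T3).
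\end{proof}

Suppose that $x\leq n$ and $10\Lambda\sqrt{x/v}\leq a\leq x/4$, and that $s^\pm=\lfloor(x\pm2a)/v\rfloor$ are at most $\tau$. Then~(ii), (iii) and~(T2) give, for every interval $J\subseteq[x,x+a]$,
\begin{equation}\label{eq:sandwich}
A_{s^+}\cap J\cap\big[0,n-\Lambda\sqrt{s^+}\big)\ \subseteq\ S\cap J\ \subseteq\ A_{s^-}\cap J .
\end{equation}

\begin{prop}\label{prop:count}
W.o.p., for all $x\in[0,n]$, we have $|S\cap[0,x]|=\mu\sqrt{x/n}+\tO\big(1+(vx)^{1/3}\big)$.
\end{prop}

\begin{proof}
Let $K$ be large, $y_0=\min\{n,\ell^K/v\}$ and $s_0=\min\{\tau,y_0/v\}$. Both $v\sqrt{s_0}$ and $y_0/\sqrt{s_0}$ are $\tO(1)$. Let $s\leq s_0$ be a power of two. By~(ii), the spine nodes with age in $[\lfloor s/2\rfloor,s)$ have keys below $vs+6\Lambda\sqrt s$. There are $\tO(1)$ of them, by~(T2) and~\eqref{eq:end}, or by regularity if $s=1$. Likewise, $[0,y_0]$ contains $\tO(1)$ keys of nodes of age at least $s_0/2$. This proves the claim for $x\leq y_0$.

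If $y_0<n$, then $vn>\ell^K$ and $\tau=\lfloor2n/v\rfloor$. Cover $[y_0,n]$ by consecutive intervals $[y,y+a]$ with $a=y(vy)^{-1/6}$. For $K$ large, \eqref{eq:sandwich} applies to each of them, and $a/\sqrt{y/v}=(vy)^{1/3}$. Thus \eqref{eq:conc} and~\eqref{eq:end} give, for every interval $J\subseteq[y,y+a]\cap[0,n]$,
\[
|S\cap J|=\int_J\rho(z/v)\,dz+\tO\big((vy)^{1/6}\big).
\]
There are $O((vy)^{1/6})$ intervals of the cover between $y$ and $2y$. Summing the errors and using~\eqref{eq:int} completes the proof.
\end{proof}

\subsection{Degeneration of the tree}\label{sec:shape}

It remains to control the subtrees hanging from the spine.

\begin{proof}[Proof of Theorem~\ref{thm:shape}]
Let $1\leq s\leq\tau$. By Proposition~\ref{prop:conc}(a), $A_s$ meets every subinterval of $[0,n]$ of length $4\Lambda\sqrt s$. Together with~(i) and~(iii), this shows that every subinterval of $[0,n]$ of length $16\Lambda\sqrt s$ contains a key of $S$ or the key of a node of age at least $s$.

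Fix a node, and consider those of its ancestors which are off the spine and have age in $[\lfloor s/2\rfloor,s)$. The subtree of the highest one contains no node of the spine and, by~(T1), no node of age at least $s$. Its keys are consecutive, so they span an interval of length at most $16\Lambda\sqrt s$. By~(T2) and~\eqref{eq:end}, or by regularity if $s=1$, there are $\tO(1)$ such ancestors. Letting $s$ range over $\tau$ and the smaller powers of two covers all ages below $\tau$.

Now consider the nodes of age $\tau$. If $vn>\ell^K$ with $K$ large, there are none, since every path moves by more than $n$ in time $\tau$. Otherwise $n/\sqrt\tau=\tO(1)$, and there are $\tO(1)$ of them by~\eqref{eq:end}.

Every node is thus within distance $\tO(1)$ of the spine. Writing $z_i$ for the $i$-th smallest key, we deduce that
\begin{equation}\label{eq:depth}
d_i=|S\cap(z_i,n]|+\tO(1).
\end{equation}
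By Chernoff's bound, $\sqrt{z_i}=\sqrt i+\tO(1)$ for all $i$, w.o.p. Since $\mu=O(\sqrt n)$, the theorem follows from Proposition~\ref{prop:count}.
\end{proof}

\subsection{Gaussian limit of the depths}\label{sec:clt}

We now combine~\eqref{eq:sandwich} with Proposition~\ref{prop:blocks}.

\begin{proof}[Proof of Theorem~\ref{thm:clt}]
Apply~\eqref{eq:sandwich} to each block $J_j$, with $x=x_j$ and $a=x_j^{1/2+\varepsilon}$. We obtain w.o.p.\ $U_j^+\leq|S\cap J_j|\leq U_j^-$, where both families $(U_j^\pm)$ satisfy Proposition~\ref{prop:blocks}. Taking $g=1$, the ordered variables $\sum_jU_j^+\leq\sum_jU_j^-$ have the same limit law under the same normalization. Their difference is therefore $o(n^{1/4})$ in probability.

Let $g$ be piecewise Lipschitz. Replacing $g(x/n)$ by $g(x_j/n)$ for the keys $x\in S\cap J_j$ creates a total error $\tO(n^\varepsilon)$. By~(ii) and~\eqref{eq:end}, $\tO(n^\varepsilon)$ keys of $S$ lie beyond the last block. By Proposition~\ref{prop:count}, the keys of $S$ below $x_0$ contribute $\mu\int_0^{x_0/n}g\,d\nu+\tO(n^{7/30})$. All these errors are $o(n^{1/4})$, so
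\begin{equation}\label{eq:white}
\frac1{\sqrt{\kappa\mu}}\Big(\sum_{x\in S}g(x/n)-\mu\int_0^1g\,d\nu\Big)\longrightarrow\textsc{Normal}\Big(0,\int_0^1g^2\,d\nu\Big).
\end{equation}
By the Cram\'er--Wold device, these statistics converge jointly to the integrals of a white noise with variance measure $\nu$.

We have $z_i=i+\tO(\sqrt n)$ w.o.p. For fixed $u>0$, (ii) and~\eqref{eq:end} show that $\tO(1)$ keys of $S$ lie within $\tO(\sqrt n)$ of $un$. By~\eqref{eq:depth}, the variables $d_{\lceil un\rceil}$, $h$ and $\bar d$ are thus within $\tO(1)$ of the sum in~\eqref{eq:white}, for $g=\one_{[u,1]}$, $g=1$ and $g(y)=y$ respectively. We conclude using
\[
\nu([u,1])=1-\sqrt u,\qquad\int_0^1y\,\nu(dy)=\frac13,\qquad\int_0^1y^2\,\nu(dy)=\frac15 .\qedhere
\]
\end{proof}

\subsection{The other types of convergence}\label{sec:ghp}

Two weighted metric spaces are at GHP distance at most $\delta$ if some correspondence of distortion at most $2\delta$ supports a coupling of their measures. We build such a correspondence as in~\cite[Section~4.2]{Cor}.

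\begin{proof}[Proof of Theorem~\ref{thm:ghp}]
For $K$ large, Proposition~\ref{prop:const} shows that the errors in Theorem~\ref{thm:shape} and Proposition~\ref{prop:count} are $o(\mu)$. By the Borel--Cantelli lemma, these estimates almost surely hold for all large $n$. The distance between the keys of ranks $i<j$ is then, uniformly,
\[
|S\cap(z_i,z_j]|+\tO(1)=\mu\big(\sqrt{j/n}-\sqrt{i/n}\big)+o(\mu).
\]
Match the key of rank $i$ with $[\sqrt{(i-1)/n},\sqrt{i/n}]$, which has mass $1/n$ under $2y\,dy$. This correspondence supports a coupling and has distortion $o(1)$.

For fixed $k$, Proposition~\ref{prop:count} also shows that the spine node at depth $k$ has rank $n-o(n)$. Its subtree contains all smaller keys, which proves the second claim.
\end{proof}

\section{Discussions}

In this section we extend the results to a second deletion algorithm and list some remaining questions.

\subsection{The textbook algorithm}\label{sec:knuth}

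Most implementations add a shortcut due to Knuth~\cite[Section~6.2.2]{Knu} to the right deletion: if $w$ has a right child but no left child, then $w$ itself is removed.

\begin{prop}
For $p=1$, Theorems~\ref{thm:clt}, \ref{thm:shape} and~\ref{thm:ghp} also hold with this shortcut, with the same constants.
\end{prop}

\begin{proof}
Facts~(T1) and~(T2) are unchanged, and~(T3) was only used for~(i) and~(iii) in Lemma~\ref{lem:spine}. The only spine node without a left child holds the minimum, and its path jumps to the new minimum. So a path on the spine stays there while it is in $[0,n]$, and~(iii) holds.

For~(i), replace the path started at time $-s$ by a \emph{trail}. A trail moves as a path, except that it steps back to the preceding key when its node is removed by the shortcut. That key is held by an ancestor, so~(T3) holds for trails. Measure time from the start of the trail. It suffices to show that, until the trail leaves $[\ell,n-\ell]$, its displacement at time $u\leq s$ is $u+\tO(\sqrt s)$. Then~(i) follows with a larger $\Lambda$.

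Let $u_0=\ell^K$. A prescribed sequence of $k$ steps to the left or right, each made when the current key dies, is completed by time $u_0$ with probability at most $u_0^k/k!$. There are $2^k$ sequences from each key. So w.o.p.\ every trail makes at most $10u_0$ steps by time $u_0$, and moves by $\tO(1)$.

Now let $u=2^ju_0$ and $u\leq u'\leq2u$, and suppose that the trail steps back $k$ times during $[u,u']$. By Proposition~\ref{prop:conc}(a) and the Cauchy--Schwarz inequality, it moves by $u'-u+\tO(R)$ during this period, where $R=\sqrt{(k+1)u}+k$.

The $k$ nodes which receive the trail at these steps existed at its start, so their keys have followed paths $X^1,\ldots,X^k$ since then. After the $i$-th step back, the trail follows $X^i$ until it steps onto $X^{i+1}$, which lies strictly to the left. As paths preserve their order, $X^k_u<\cdots<X^1_u$, and these positions are to the left of the trail at time $u$. Since $X^k$ carries the trail at time $u'$, they all lie in an interval of length $\tO(R)$. Now~\eqref{eq:end}, applied to the period $[0,u]$, gives
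\[
k\leq\ell^C\big(\sqrt{k+1}+k/\sqrt u\big),
\]
with $C$ independent of $K$. For $K$ large this forces $k=\tO(1)$, and so $R=\tO(\sqrt u)$. Summing over $j$ completes the proof.
\end{proof}

\subsection{Open problems}

Our estimates lose powers of $\log n$. They do not give the exact order of the height of the hanging subtrees, which we expect to be logarithmic. Nor do they describe the tree when $n(2p-1)$ is at most polylogarithmic. Comparing $\mu$ with $\log n$ suggests that the spine starts to dominate the height when $n(2p-1)$ is of order $\log^2n$. For Mallows trees the corresponding threshold is $n(1-q)$ of order $\log n$~\cite{ABC}.

We have no closed form for $v$ and $\sigma$ when $p<1$. We have also not treated the rule with $p<1$ in which every node with at most one child is removed directly. A path may then lose its place on the spine without meeting another path, so the first inclusion in~\eqref{eq:sandwich} can fail. We conjecture that Theorem~\ref{thm:clt} remains true for this rule.

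\end{document}
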